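\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,cite,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\begin{document}

\begin{abstract}
In 1997 Oda asked whether every smooth lattice polytope has the integer decomposition property. Tran and Yu tied this question, known as the Smooth Polytope Conjecture, to the existence of competitive equilibrium in product-mix auctions. The conjecture was settled in dimension three in 2026. We prove it in dimension four. Equivalently, every ample line bundle on a smooth projective toric fourfold is projectively normal. It follows that an auction with four types of product has competitive equilibrium if the agents share a concave valuation with smooth demand sets. The proof rounds fractional allocations by means of Minkowski averages of lattice parallelepipeds, and it uses no computer calculations.
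\end{abstract}

\title[Smooth Polytopes in Dimension Four]{Product-Mix Auctions and Smooth Polytopes in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

In a product-mix auction \cite{Klemperer}, agents bid on bundles of several types of indivisible goods, and the auctioneer announces one price for each type. The aim is a {\em competitive equilibrium}: prices at which the supply can be handed out so that everyone receives a bundle she likes best. With divisible goods and concave valuations such prices always exist. With indivisible goods the resulting fractional allocation has to be rounded, and this can be impossible even if all agents are alike. The Unimodularity Theorem of Danilov, Koshevoy and Murota \cite{DKM} and Baldwin and Klemperer \cite{BK} guarantees equilibrium when all the directions in which demand can change form one unimodular set.

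Tran and Yu \cite{TY} asked what remains true when unimodularity is required only locally, at each vertex of each demand set. Polytopes with this property are called {\em smooth}. For identical agents, their question is whether smooth polytopes have the integer decomposition property. This is the Smooth Polytope Conjecture, which goes back to a 1997 problem of Oda \cite{Oda} on the projective normality of smooth toric varieties.

In the plane much more is true, by work of Fakhruddin \cite{Fak} and of Haase, Nill, Paffenholz and Santos \cite{HNPS}. In arbitrary dimension the conjecture is known for special families, such as polytopes with long edges \cite{Gub} and combinatorial products of simplices \cite{Ikeda, CLL}. In dimension three, the centrally symmetric case was proved in \cite{Beck}, and the general case was settled in 2026. Curtis and Liu \cite{CL} give a short proof, and report that the first proof was produced by an AI system and communicated to them by Micha{\l}ek. Their argument treats points within a few lattice steps of the boundary by planar methods, and the other points by a width estimate and a numerical bound on the three-dimensional flatness constant. To our knowledge, the conjecture has been open in every dimension above three.

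This paper proves the conjecture in dimension four (cf.\ Theorem~\ref{thm:main}). Like Curtis and Liu, we separate points near the boundary from the rest. In place of flatness we use the fact that a Minkowski average of lattice parallelepipeds contains a lattice point, however it is translated (cf.\ Theorem~\ref{thm:cover}). This reduces the problem to placing one parallelepiped near each vertex, and it applies as soon as a point is one to three lattice steps away from the facets. Parallelepipeds also appear in \cite{Gub, Beck}, where they are used to cover the polytope or a part of it. Ours need not cover anything.

We state the main theorem and its consequence for auctions in \S\ref{sec:auctions}. The tools are developed in \S\ref{sec:smooth} and \S\ref{sec:boxes}, and \S\ref{sec:three} collects what we need in dimension three. In \S\ref{sec:four} we reduce the main theorem to a statement about a single vertex, which is proved in \S\ref{sec:local}. We close in \S\ref{sec:higher} with what remains open.

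\vskip12pt
\noindent \textbf{Notations.} We write $\ell\Delta_r$ for any polytope lattice equivalent to the $\ell$-th dilate of the standard $r$-simplex. The polytopes $\Delta_1,\Delta_2,\Delta_3$ are the unit edge, unit triangle and unit tetrahedron. Lengths are lattice lengths, and $\one=(1,\dots,1)$. A lattice point of $A+B$ {\em splits} if it is the sum of a lattice point of $A$ and a lattice point of $B$.

\section{Product-Mix Auctions and the Main Theorem.}
\label{sec:auctions}

A lattice polytope $P\subset\R^n$ is {\em smooth} if the primitive edge vectors at each vertex are part of a basis of $\Z^n$. It has the {\em integer decomposition property} (IDP) if for all $k\geq1$, each lattice point of $kP$ is a sum of $k$ lattice points of $P$.

\begin{theorem}\label{thm:main}
Every smooth lattice polytope of dimension at most four has IDP.
\end{theorem}

We recall the economic setting from \cite{TY}. With $n$ types of product, a valuation is a function $u:A\to\R$ on a finite set $A\subset\Z^n$. Its {\em demand set} $D_u(p)$ at the price $p\in\R^n$ consists of the bundles $a\in A$ that maximize $u(a)-p\cdot a$. The polytopes $\conv D_u(p)$ subdivide $\conv A$. The valuation is {\em concave} if each $D_u(p)$ contains all lattice points of its convex hull. An auction with valuations $u^j:A^j\to\R$, $j=1,\dots,J$, {\em has competitive equilibrium} if every lattice point of $\conv(A^1+\dots+A^J)$ lies in $D_{u^1}(p)+\dots+D_{u^J}(p)$ for some $p$.

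\begin{corollary}\label{cor:auction}
Consider a product-mix auction with $n\leq4$ product types and any number of agents, all with the same concave valuation $u$. If the polytopes $\conv D_u(p)$ are smooth, then the auction has competitive equilibrium.
\end{corollary}

\begin{proof}
Given a supply $a$, choose $p$ with $a/J\in\conv D_u(p)$. By Theorem~\ref{thm:main}, $a$ is a sum of $J$ lattice points of $\conv D_u(p)$. By concavity these are demanded at $p$.
\end{proof}

\begin{example}
Smoothness cannot be dropped. If two agents have a valuation supported on $\{(0,0,0),(1,1,0),(1,0,1),(0,1,1)\}$, then the supply $(1,1,1)$ cannot be allocated \cite{TY}. On the other hand, smoothness allows every demand type. Any finite set of integer directions occurs among the edges of a zonotope, and hence among the edges of a smooth polytope whose normal fan refines that of the zonotope. So Corollary~\ref{cor:auction} covers auctions to which the Unimodularity Theorem does not apply.
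\end{example}

\section{Smooth polytopes.}
\label{sec:smooth}

Throughout this section $P\subset\R^n$ is a full-dimensional smooth polytope with normal fan $\Sigma$.

\subsection{Local coordinates}
Let $F$ be a facet with primitive inner normal $\nu_F$. Its {\em slack} is the affine function $s_F(y)=\nu_F\cdot y-\alpha_F$ that vanishes on $F$. We often name a facet by its slack. The slacks $x_1,\dots,x_n$ of the facets $F_1,\dots,F_n$ through a vertex $v$ are the {\em coordinates at $v$}. They identify the lattice with $\Z^n$ and $v$ with $0$. {\em Edge $j$} is the edge at $v$ that leaves $F_j$. Its direction is $e_j$, and it {\em ends on} the facet that contains its other endpoint but not $v$. If it has length $h$, then by smoothness at the other endpoint, this facet has slack
\begin{equation}\label{eq:end}
h-x_j+\sum_{i\neq j}m_ix_i,\qquad m_i\in\Z,
\end{equation}
and the primitive edge vectors at that endpoint are $-e_j$ and $e_i+m_ie_j$. If $h=1$, evaluating at $e_i$ gives $m_i\geq-1$. Equality holds if and only if edge $i$ ends on the same facet, that is, edges $i$ and $j$ span a unit triangle.

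The next lemma decides whether a lattice point close to a face lies in $P$. It is our way of controlling distant facets, about which we know nothing.

\begin{lemma}\label{lem:member}
Let $Y=F_1\cap\dots\cap F_r$ be a face of $P$, and let $t=s_{F_1}+\dots+s_{F_r}$. Let $y$ be a lattice point with $t(y)\leq2$ and $s_F(y)\geq0$ for every facet $F$ that meets $Y$. Define the {\em carrier} of $y$ to be the intersection of $Y$ with those of these facets that have $s_F(y)=0$.

If $y\notin P$, then $t(y)=2$, and there is a facet $G$ with $s_G(y)<0$ and the following property. At every vertex of the carrier, and for every $j\leq r$ with $s_{F_j}(y)>0$, the edge leaving $F_j$ is a unit edge that ends on $G$.
\end{lemma}

\begin{proof}
Join $y$ to an interior point of $P$ with $t<1$. The segment leaves $P$ through a facet $G$ with $s_G(y)<0$, at a point where $t<\max(1,t(y))$. Some vertex $w'$ of $G$ satisfies the same inequality. As $G$ does not meet $Y$, we get $t(w')=1$ and $t(y)=2$. An edge from $w'$ along which $t$ decreases is a unit edge that leads to a vertex $w$ of $Y$. In the coordinates at $w$ we have $s_G=1+\sum_i m_ix_i$. Here all $m_i\geq-1$, and $m_i\geq0$ for $i>r$ since $G\cap Y=\emptyset$.

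The coordinates of $y$ are nonnegative, and the first $r$ add up to $2$. So $s_G(y)<0$ implies that whenever $x_i(y)>0$, we have $m_i=-1$ if $i\leq r$, and $m_i=0$ if $i>r$. In particular, every facet $F_i$ with $m_i\neq0$ contains the carrier. The same formula therefore expresses $s_G$ in the coordinates at any vertex of the carrier, and the claim follows.
\end{proof}

\subsection{Slices}
A {\em $\Sigma$-polytope} is a lattice polytope $A$ whose normal fan is refined by $\Sigma$. It is {\em strict} if its normal fan equals $\Sigma$. Recall the standard description \cite[\S6.1]{CLS}. Given integers $\alpha_F$ and a maximal cone $\sigma$, let $v_\sigma$ solve the equations $\nu_F\cdot y=\alpha_F$ for $\nu_F\in\sigma$. The system $\nu_F\cdot y\geq\alpha_F$ is {\em nef} if every $v_\sigma$ satisfies it. Nef systems correspond bijectively to $\Sigma$-polytopes $A=\conv\{v_\sigma\}$, and $A$ is strict when the $v_\sigma$ are distinct. In particular $A$ has its own slacks. Both $\alpha_F$ and $v_\sigma$ are additive under Minkowski sum.

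Fix a face $Y=F_1\cap\dots\cap F_r$ of $P$, with normal fan $\Sigma_Y$. For $d\in\Z_{\geq0}^r$, the {\em slice} $A_d$ is the set of points of $A$ whose slacks for $F_1,\dots,F_r$ are $d_1,\dots,d_r$. Call it {\em full} if it contains $v_\sigma(A)+\sum_{i\leq r}d_ie_i$ for the normal cone $\sigma$ of every vertex of $Y$, where the $e_i$ are the edge vectors at that vertex. In this case the inequalities of the facets meeting $Y$ restrict to a nef system for $\Sigma_Y$. So a full slice is the convex hull of these points, and is a lattice translate of a $\Sigma_Y$-polytope. It follows that
\begin{equation}\label{eq:slice}
(A+B)_{d+d'}=A_d+B_{d'}\quad\text{if $A_d$ and $B_{d'}$ are full,}
\end{equation}
and this slice is full again. The slices $P_d$ with $\sum d_i\leq1$ are full. Hence $(kP)_d$ is full if $\sum d_i\leq k$, and it is strict if $\sum d_i<k$.

\begin{definition}
The polytope $P$ is {\em thin} if the slacks of some of its facets $F_0,\dots,F_r$ add up to the constant $1$. We then call $F_1\cap\dots\cap F_r$ a {\em base} of $P$.
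\end{definition}

Each vertex of a thin polytope lies on all but one of $F_0,\dots,F_r$. The $r$ edges that leave these facets are unit edges ending on the remaining one. The following reduction is standard for toric projective bundles, compare \cite{Ikeda, CLL}.

\begin{lemma}\label{lem:thin}
Let $P$ be thin with base $Y$, and let $A,B$ be $\Sigma$-polytopes. Each lattice point of $A+B$ lies in a sum $A_d+B_{d'}$ of full slices. If $A$ is strict then so is $A_d$, and likewise for $B$.
\end{lemma}

\begin{proof}
The slacks of $A$ for $F_0,\dots,F_r$ add up to a constant $\alpha$, and those of $B$ to a constant $\beta$. If $\sigma$ belongs to a vertex of $Y$, then $v_\sigma(A)+\alpha e_i$ is the point $v_{\sigma'}(A)$ of an adjacent cone, for each $i\leq r$. So if $\sum d_i\leq\alpha$, then $A_d$ is full and is a Minkowski convex combination of the faces $A_0,A_{\alpha e_1},\dots,A_{\alpha e_r}$. These faces are strict if $A$ is. The slacks for $F_1,\dots,F_r$ of a lattice point of $A+B$ add up to at most $\alpha+\beta$. Write their vector as $d+d'$ with $\sum d_i\leq\alpha$ and $\sum d'_i\leq\beta$, and apply \eqref{eq:slice}.
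\end{proof}

\subsection{Two results from the literature}
The first concerns the plane. For smooth $A$, part (i) is due to Fakhruddin \cite{Fak}.

\begin{theorem}[{\cite[Theorem 1.1 and Proposition 2.1]{HNPS}}]\label{thm:plane}
Let $A,B\subset\R^2$ be lattice polytopes.
\begin{enumerate}
\item[(i)] If the normal fan of $A$ refines that of $B$, then every lattice point of $A+B$ splits.
\item[(ii)] Suppose $A$ and $B$ are polygons, and $A\cap B$ is nonempty but contains no lattice point. Then $A\cap B$ is a quadrilateral with two opposite sides on the boundary of $A$ and the other two on the boundary of $B$.
\end{enumerate}
\end{theorem}

The second is Reid's description of the extremal rays of a smooth projective toric variety, stated for polytopes. See also \cite{Cas}.

\begin{theorem}[\cite{Reid}]\label{thm:reid}
There is a family of faces $S=\ell\Delta_r$ of $P$, with $\ell,r\geq1$ depending on $S$, such that the following hold. The facets $F_0,\dots,F_r$ that meet $S$ without containing it satisfy
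\[
s_{F_0}+\dots+s_{F_r}=\ell+\sum_{F\supseteq S}c_Fs_F\quad\text{with integers }c_F\geq0.
\]
For integers $d_F$, the system $s_F\geq d_F$ is nef if and only if $d_{F_0}+\dots+d_{F_r}\leq\ell+\sum c_Fd_F$ for every $S$ in the family.
\end{theorem}

\section{Rounding with boxes.}
\label{sec:boxes}

A {\em box} in $\R^n$ is a parallelepiped
\[
B=[y;\,g_1,\dots,g_n]:=y+[0,g_1]+\dots+[0,g_n],
\]
where $y\in\R^n$ and the vectors $g_i\in\Z^n$ are linearly independent. It is a {\em lattice box} if $y\in\Z^n$. We call its vertices {\em corners}, and write $\delta(B)=2y+\sum g_i$ for twice its center.

Clearly every box contains a lattice point. This remains true for averages of boxes with unrelated edge vectors. The idea is to round to the nearest lattice point in a well chosen Euclidean metric. The metric comes from the scaling method of Barthe \cite{Barthe} and Forster \cite{Forster}. For covering properties of general Minkowski sums, see \cite{CFK}.

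\begin{theorem}\label{thm:cover}
Let $B_1,\dots,B_N$ be boxes in $\R^n$, and let $\lambda_i\geq0$ with $\sum\lambda_i=1$. Then $\sum\lambda_iB_i$ contains a lattice point.
\end{theorem}

\begin{proof}
List the edge vectors of all the boxes as $g_1,\dots,g_{nN}$, and put $\mu_l=\lambda_i$ if $g_l$ comes from $B_i$. Then $\sum\lambda_iB_i=c+\sum\mu_l[-g_l/2,g_l/2]$ for some $c\in\R^n$. For $\tau\in\R^{nN}$ define
\[
M(\tau)=\sum_l e^{\tau_l}g_lg_l^\top,\qquad \Phi(\tau)=\log\det M(\tau)-\sum_l\mu_l\tau_l .
\]
The edge vectors of $B_i$ have a nonzero integer determinant. So by the Cauchy--Binet formula, $\log\det M(\tau)$ is at least the sum of the $\tau_l$ that belong to $B_i$. Averaging over $i$ gives $\Phi\geq0$. For $\varepsilon>0$, let $\tau$ minimize $\Phi(\tau)+\varepsilon\|\tau\|^2$. Then $\varepsilon\|\tau\|^2\leq\Phi(0)$, and hence $\|\nabla\Phi(\tau)\|=2\varepsilon\|\tau\|\leq2\sqrt{\varepsilon\Phi(0)}$.

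Put $M=M(\tau)$, $\langle x,x'\rangle=x^\top M^{-1}x'$ and $\mu_l'=e^{\tau_l}\langle g_l,g_l\rangle$. Since $\partial\Phi/\partial\tau_l=\mu'_l-\mu_l$, we have $\mu'_l\to\mu_l$ as $\varepsilon\to0$. Let $y$ be a lattice point nearest to $c$ for this inner product. Comparing $y$ with $y\pm g_l$ gives $|\langle y-c,g_l\rangle|\leq\langle g_l,g_l\rangle/2$. Therefore
\[
y-c=MM^{-1}(y-c)=\sum_l e^{\tau_l}\langle y-c,g_l\rangle\,g_l\ \in\ \sum_l\mu_l'[-g_l/2,g_l/2].
\]
These sets stay bounded, so one lattice point $y$ occurs for a sequence of $\varepsilon$ tending to $0$. Passing to the limit proves the theorem.
\end{proof}

\begin{corollary}\label{cor:round}
Let $\Sigma$ be a complete fan, let $K,K'\subset\R^n$ be convex sets, and let $z\in\Z^n$. Suppose that for each maximal cone $\sigma$ there are a box $B_\sigma$ and a vector $p_\sigma$ with
\[
B_\sigma\subset K,\qquad B_\sigma+p_\sigma\subset K',\qquad \nu\cdot(\delta(B_\sigma)+p_\sigma)\leq\nu\cdot z\ \text{ for all }\nu\in\sigma .
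\]
Then $z$ is the sum of a lattice point of $K$ and a lattice point of $K'$.
\end{corollary}

\begin{proof}
No linear functional is smaller at $z$ than at all the points $\delta(B_\sigma)+p_\sigma$. So $z$ is a convex combination $\sum\lambda_\sigma(\delta(B_\sigma)+p_\sigma)$. Let $y$ be a lattice point of $\sum\lambda_\sigma B_\sigma\subset K$. Since $\delta(B_\sigma)-B_\sigma=B_\sigma$, we have $z-y\in\sum\lambda_\sigma(B_\sigma+p_\sigma)\subset K'$.
\end{proof}

The obvious box at a vertex of a smooth polytope is the unit cube of the local coordinates. It need not fit.

\begin{lemma}\label{lem:cube}
Use the coordinates at a vertex of a smooth polytope $P$ of dimension $n$.
\begin{enumerate}
\item[(i)] If $[0,1]^n\not\subset P$, then $P$ has a face $\ell\Delta_r$ with $\ell<r$, possibly $P$ itself. In particular, $e_i+e_j\in P$ for $i\neq j$ unless edges $i$ and $j$ span a unit triangle.
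\item[(ii)] If $\one$ is the only corner of $[0,1]^n$ outside $P$, then $P$ contains no box.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose there is no such face, and let $y\in\{0,1\}^n$. Put $d_F=s_F(y)$ for the facets through the vertex, and $d_F=0$ otherwise. The facets $F_0,\dots,F_r$ of Theorem~\ref{thm:reid} have no common point, so $d_{F_0}+\dots+d_{F_r}\leq r\leq\ell$. Thus the system $s_F\geq d_F$ is nef. As $y$ is one of its points $v_\sigma$, it lies in $P$. For the last claim, apply this to a $2$-face.

(ii) A slack that is negative at $\one$ is nonnegative at each $\one-e_j$, so it decreases in every coordinate. Hence for small $\varepsilon>0$, no point of $P$ has all coordinates at least $1-\varepsilon$. But if $B\subset P$ is a box, then $B+\varepsilon\one$ contains a lattice point, whose coordinates are all at least $1$. This is a contradiction.
\end{proof}

\section{Three types of product.}
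\label{sec:three}

We need two facts about the facets of a smooth $4$-polytope: which of them contain a box, and that lattice points split in sums of their strict slices.

\begin{definition}
A smooth $3$-polytope is a {\em prism} if three of its slacks add up to $1$. It is a {\em frustum} if it is lattice equivalent to
\[
\{x\in\R^3_{\geq0}\mid x_3\leq1,\ x_1+x_2\leq1+\kappa x_3\}
\]
for an integer $\kappa\geq1$. It is {\em exceptional} if it is $\Delta_3$, $2\Delta_3$, a prism or a frustum.
\end{definition}

A prism is thin with a segment as base. Its two other facets are disjoint unit triangles, which contain all its vertices. A frustum is thin with a triangle as base. It has a {\em small} triangle $\Delta_2$ and a {\em large} triangle $(1+\kappa)\Delta_2$. Applying Lemma~\ref{lem:thin} once or twice gives the following special case of \cite{Ikeda, CLL}.

\begin{lemma}\label{lem:exceptional}
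If $\Sigma$ is the normal fan of $\Delta_r$ or of an exceptional polytope, then every lattice point in a sum of two $\Sigma$-polytopes splits. \qed
\end{lemma}

At a unit triangle the cube does not fit, but a tilted box usually does.

\begin{lemma}\label{lem:tilt}
Let $P$ be a smooth $3$-polytope. Suppose that at some vertex, edges $1$ and $2$ end on $a=\ell-x_1-x_2+cx_3$, and edge $3$ ends on $b=h-x_3+m_1x_1+m_2x_2$, where $m_1\geq m_2$. If $c\geq1$ and $b\neq1-x_3$, then $P$ contains $[0;\,e_2,e_3,e_1+e_3]$.
\end{lemma}

\begin{proof}
We have $a\geq0$ at all corners, and $a>0$ at the corners $(1,0,2)$ and $(1,1,2)$. By Lemma~\ref{lem:member} with $Y=F_3$, only these two can lie outside $P$, and only if $h=1$ and $b$ is negative there. If $h=1$, then $m_2\geq0$ because $a\neq b$. So $m_1\geq1$, and $b\geq0$ at both corners.
\end{proof}

\begin{proposition}\label{prop:nobox}
A smooth $3$-polytope that contains no box is exceptional.
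\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cube}(i), it is $2\Delta_3$ or it has a unit triangle. In the second case use the notation of Lemma~\ref{lem:tilt}, with $\ell=1$ and $c\geq-1$. If $c=-1$ the polytope is $\Delta_3$, and if $c=0$ it is a prism. If $c\geq1$, then $b=1-x_3$ and it is a frustum.
\end{proof}

The case $P=Q$ of the next proposition is the theorem of \cite{CL}.

\begin{proposition}\label{prop:three}
Let $P$ and $Q$ be smooth polytopes of dimension at most three with the same normal fan $\Sigma$. Then every lattice point $z$ of $P+Q$ splits.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:plane}(i) we may assume that the dimension is three and that all slacks of $z$ in $P+Q$ are at least $1$. By the same theorem and Lemma~\ref{lem:thin}, we may assume that $\Sigma$ is not the normal fan of a thin polytope. So $P$ and $Q$ are not exceptional. By \eqref{eq:slice} and Lemma~\ref{lem:exceptional}, we may assume that $z$ has slack at least $2$ for each triangular facet.

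Let $\sigma$ be a maximal cone, and use the coordinates at $v_\sigma$ in both polytopes. If neither has a unit triangle at $v_\sigma$, then both contain the unit cube, by Lemma~\ref{lem:cube} and Proposition~\ref{prop:nobox}. Here $\delta=(1,1,1)$. Otherwise, say $F_3$ is a unit triangle in one of them. The numbers $c,m_1,m_2$ of Lemma~\ref{lem:tilt} depend only on $\Sigma$, and its hypotheses hold for both polytopes because neither is thin. So both contain the same tilted box, with $\delta=(1,1,2)$. Now apply Corollary~\ref{cor:round} with $K=P$, $K'=Q$ and $p_\sigma=v_\sigma(Q)-v_\sigma(P)$.
\end{proof}

\section{Four types of product.}
\label{sec:four}

By induction on $k$, a polytope $P$ has IDP if every lattice point of $P+(k-1)P$ splits for all $k\geq2$. Proposition~\ref{prop:three} gives this in dimension at most three. From here to the end of \S\ref{sec:local} we suppose, for a contradiction, that $P\subset\R^4$ is a smooth $4$-polytope and that $z$ is a lattice point of $P+(k-1)P$ that does not split. Let $z_F=k\,s_F(z/k)$ be the slack of $z$ in $kP$. When working at a vertex, we write $z_i$ for $z_{F_i}$.

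We first show that $z$ cannot be very close to the boundary. Then we remove one kind of facet near which there may be no room for a box.

\subsection{Supplies near the boundary}

\begin{lemma}\label{lem:boundary}
The following hold.
\begin{enumerate}
\item[(a)] $P$ is not thin.
\item[(b)] $z_F\geq k-1$ for every facet $F$.
\item[(c)] $z_F\geq k+1$ if $F$ is exceptional.
\item[(d)] $z_F\geq2$ if $F$ is thin.
\item[(e)] Any two facets with $z_F=1$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:thin} and Proposition~\ref{prop:three}. For the next three parts, slice along $F$ and use \eqref{eq:slice}. If $z_F\leq k-2$, then $z\in P_0+((k-1)P)_{z_F}$ with both slices strict, so $z$ splits by Proposition~\ref{prop:three}. If $z_F\leq k$, then $z$ lies in a sum of full slices, so it splits for exceptional $F$ by Lemma~\ref{lem:exceptional}. If $z_F=1$, then $k=2$ and $z\in P_0+P_1$ with $P_0$ strict. So $z$ splits for thin $F$ by Lemma~\ref{lem:thin} and Theorem~\ref{thm:plane}(i).

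For (e) we follow the proof of \cite[Theorem 1.1]{HNPS}, with an edge replaced by a nearby chord as in \cite[\S2]{CL}. Suppose $z_{F_1}=z_{F_2}=1$ and $Y=F_1\cap F_2\neq\emptyset$. Then $k=2$ and $z\in A+B$, where $A=P_{(1,0)}$ and $B=P_{(0,1)}$.

Let $F$ be a facet that cuts out an edge of $Y$. We claim that $A$ contains a unit segment parallel to this edge on which $s_F\leq1$. Use the coordinates at an endpoint, with $F=F_3$. If edges $1$ and $4$ do not span a unit triangle, take $[e_1,e_1+e_4]$. Otherwise they end on a facet whose slack on $F_2$ is $1-x_1-x_4+cx_3$. Here $c\geq1$, since $F_2$ is not thin by (d). Then $[e_1+e_3,e_1+e_3+e_4]$ lies in $A$, by Lemma~\ref{lem:member} applied to the triangle. The claim holds for $B$ as well, so both $A$ and $B$ are polygons.

As $z$ does not split, $A\cap(z-B)$ is a quadrilateral as in Theorem~\ref{thm:plane}(ii). Let $g,g'$ be its sides on the boundary of $z-B$, and let $L,L'$ be the lines through its other two sides. For some $F$ as above, $g$ is the intersection of $A$ with the lattice line $s_F=z_F$, and the quadrilateral lies in $s_F\leq z_F$. The side $g$ contains no lattice point, so its length is less than $1$. Since $z_F\geq1$, the claim gives a longer parallel chord of $A$ on the same side of $g$ as the quadrilateral. But $A$ lies between $L$ and $L'$, so these lines meet beyond $g$. For the same reason they meet beyond $g'$, which is impossible.
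\end{proof}

\subsection{Restoring truncated vertices}
Call a facet $E$ a {\em cap} if it is a unit tetrahedron and the slacks of its four neighbors add up to $1+s_E$. These four slacks form a system of lattice coordinates. Let $w$ be its origin, so that $E$ has the vertices $w+e_i$. The cone spanned by the four normals is the union of the normal cones at the vertices of $E$. So for any facet $F$ other than $E$ and its neighbors, $\nu_F$ is not in this cone, and $s_F(w)>s_F(w+e_i)\geq0$ for some $i$. Deleting the inequality of $E$ therefore attaches the simplex $\conv(E\cup\{w\})$ and leaves a smooth polytope. We call the new vertex $w$ a {\em tip}. The four edges that left $E$ are prolonged to $w$, so a tip lies on no unit edge, and hence on no cap.

Delete caps until none is left, and call the result $\widehat P$. Its vertices are tips and vertices of $P$. If $E$ is a deleted cap, then $s_E=-1$ at its tip, and $s_E\geq0$ at all other lattice points of $\widehat P$. The facets of $\widehat P$ keep their numbers $z_F$.

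\begin{lemma}\label{lem:H}
The polytope $\widehat P$ has the following properties.
\begin{enumerate}
\item[(H1)] It is not thin, it has no cap, and it is not $\ell\Delta_4$ with $\ell\leq3$.
\item[(H2)] At each vertex all $z_i\geq1$, and at most one $z_i$ equals $1$.
\item[(H3)] $z_F\geq2$ if $F$ is thin, and $z_F\geq3$ if $F$ is exceptional.
\item[(H4)] Take either four facets of which two meet, or three facets of which one is exceptional. Then the sum of their slacks exceeds $2$ somewhere on $\widehat P$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, Lemma~\ref{lem:boundary} holds for $\widehat P$. A thin face has a unit edge at each vertex, so it contains no tip and is a face of $P$. An edge joining two tips has length at least $3$. So a facet $2\Delta_3$ contains at most one tip, and the corresponding facet of $P$ is $2\Delta_3$ or a frustum. Finally, two facets that meet in $\widehat P$ share a polygon, so they also meet in $P$.

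This gives (H2), (H3) and the first part of (H1). For (H4), evaluate at $z/k$. If four numbers $z_F$ add up to at most $2k$, then by (b) we have $k=2$ and all four equal $1$, against (e). In the second case the three numbers add up to at least $(k+1)+2(k-1)>2k$. Similarly, if $\widehat P=\ell\Delta_4$ with $\ell\leq3$, then the five numbers $z_F$ add up to at most $3k$. By (b) we get $k=2$, and by (e) the sum is at least $9$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}
The following statement is proved in \S\ref{sec:local}.

\begin{proposition}\label{prop:local}
For each vertex $v$ of $\widehat P$ there is a lattice box $B\subset\widehat P$ that contains at most one tip and satisfies $\delta(B)\leq(z_1,z_2,z_3,z_4)$ in the coordinates at $v$. If $v$ is a tip, then after reordering the coordinates, $B$ is $[0,1]^4$ or $[0,1]^3\times[1,2]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
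Let $K$ be the set of points where all slacks of $P$ are greater than $-1$, and let $K'=K+(k-2)P$. The lattice points of $K$ lie in $P$, and those of $K'$ lie in $(k-1)P$. We apply Corollary~\ref{cor:round} to these sets and the normal fan of $\widehat P$.

Let $v$ be a vertex of $\widehat P$, with the box $B$ of Proposition~\ref{prop:local}. If $v$ is not a tip, let $v'=v$. If it is a tip, order the first three coordinates so that $z_2\geq2$, and let $v'=v+e_1$. In both cases $v'\in P$, and we put $p_v=(k-2)v'$. Let $B_v=B+\varepsilon\xi$ for a small $\varepsilon>0$, where
\[
\xi=\begin{cases}0&\text{if $B$ contains no tip,}\\ v-w&\text{if $B$ contains a tip $w\neq v$,}\\ e_2&\text{if $v$ is a tip and $v\in B$.}\end{cases}
\]
All slacks of $P$ are nonnegative on $B$, except that of a cap whose tip lies in $B$. That slack is at least $-1$ on $B$ and increases in the direction $\xi$. So $B_v\subset K$ and $B_v+p_v\subset K'$.

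It remains to compare $\delta(B_v)+p_v$ with $z$ in the coordinates at the vertex $kv$ of $k\widehat P$. The vector $v-w$ has no positive coordinate, so only a tip $v$ needs attention. There the first coordinate is at most $1+(k-2)\leq z_1$, the second is at most $1+2\varepsilon\leq z_2$, and the others are at most those of $\delta(B)$. Thus Corollary~\ref{cor:round} applies and $z$ splits, a contradiction.
\end{proof}

\section{Construction of the boxes.}
\label{sec:local}

In this section we write $P$ for $\widehat P$ and use only (H1)--(H4). Call a vertex $v$ {\em good} if $P$ contains a lattice box with $\delta\leq(z_1,z_2,z_3,z_4)$ in the coordinates at $v$. We show that all vertices are good, and return to the tips at the end. Where the cube does not fit we tilt it, which raises some coordinates of $\delta$. Properties (H2) and (H3) say which coordinates we can afford to raise.

\subsection{Tetrahedra and frusta}
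Write $C=\{0,1\}^3$ and $t=x_4$.

\begin{lemma}\label{lem:raise}
Suppose that the facet $F_4$ at $v$ is exceptional. Consider the slacks of the facets that meet $F_4$ but do not contain $v$. Suppose they are nonnegative on $C\times\{1\}$ and positive on $C\times\{2\}$. Whenever two of the edges $1,2,3$ span a unit triangle, suppose they are also positive on $(C+e_i)\times\{2\}$, where $i$ is the remaining index. Then $v$ is good.
\end{lemma}

\begin{proof}
We have $z_4\geq3$. Use Lemma~\ref{lem:member} with $Y=F_4$. It gives $C\times\{1\}\subset P$, and the carrier of each point with $t=2$ named in the hypothesis contains $v$. So if edge $4$ is not a unit edge, then $P$ contains $[0,1]^3\times[1,2]$, with $\delta=(1,1,1,3)$.

Otherwise edge $4$ ends on $b=1-t+m_1x_1+m_2x_2+m_3x_3$, and each of these points lies in $P$ if $b\geq0$ there. All $m_i\geq0$ since $C\times\{1\}\subset P$, and they are not all zero by (H1). Some $i$ has both $m_i\geq1$ and $z_i\geq2$. Indeed, this follows from (H2) if two of the $m_i$ are positive. If only $m_i$ is positive, then $t+b=1$ on $F_i$, so $F_i$ is thin. Say $i=1$. If edges $2$ and $3$ do not span a unit triangle, then $P$ contains
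\begin{equation}\label{eq:tilted}
[0;\,e_2,e_3,e_4,e_1+e_4],\qquad\delta=(1,1,1,2).
\end{equation}
If they do, then $P$ contains $[e_4;\,e_1,e_2,e_3,e_1+e_4]$, with $\delta=(2,1,1,3)$.
\end{proof}

\begin{lemma}\label{lem:frustum}
If $v$ lies on a facet that is $\Delta_3$, $2\Delta_3$ or a frustum, then $v$ is good.
\end{lemma}

\begin{proof}
Let this facet be $F_4$. If it is $\ell\Delta_3$, the only slack to check in Lemma~\ref{lem:raise} is $\ell-x_1-x_2-x_3+ct$. We have $c\geq1$ by (H4), and $c\geq2$ when $\ell=1$ since there is no cap. So the lemma applies.

Let $F_4$ be a frustum. Use the coordinates at the vertex of the small triangle that is equal or adjacent to $v$. The other facets that meet $F_4$ are
\[
a=1-x_1-x_2+\kappa x_3+ct,\qquad f=1-x_3+qt,
\]
with $\kappa\geq1$ and $c,q\geq-1$. In fact $q\geq1$, since $P$ is not thin. If $c=-1$, then $F_3$ is a unit tetrahedron and $\kappa\geq2$. So $\kappa+c\geq1$ in all cases.

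If $v$ is on the large triangle, the coordinates at $v$ are $x_1,x_2,f,t$. For $(x_1,x_2,f)\in C$ and $t\geq 0$ we have $x_3\geq t$ and $a\geq-1+(\kappa+c)t$. As $F_4$ has no unit triangle at $v$, Lemma~\ref{lem:raise} applies.

Let $v$ be on the small triangle. If $c=-1$, then $v$ lies on a unit tetrahedron and is good. If $c\geq1$, then Lemma~\ref{lem:raise} applies. So let $c=0$. Then $F_3$ is a prism, and $z_3,z_4\geq3$. Put $g=e_3+e_4$. The boxes
\[
[0;\,e_2,e_3,g,g+e_1]\quad\text{and}\quad[0;\,e_1,e_3,g,g+e_2]
\]
have $\delta=(1,1,3,2)$, and $a,f\geq0$ on both. Take $Y=F_4$ in Lemma~\ref{lem:member}. At a corner of the first box with $t=2$, the slacks $x_1,x_3,a$ are positive, so the carrier contains the side $x_2=0$ of the large triangle. For the second box it contains the side $x_1=0$.

Suppose neither box lies in $P$. Then the edges leaving $F_4$ at all three vertices of the large triangle are unit edges that end on one facet $G$. Thus $s_G=1-t+mf$, and $m\geq1$ since $P$ is not thin. Consider $[0,1]^2\times[1,2]^2$, with $\delta=(1,1,3,3)$. Again $a,f\geq0$ on this box. Its corners with $t=2$ have $x_3,f\geq1$, and $x_1,x_2,a$ do not all vanish. So their carriers meet the large triangle, while $s_G\geq0$ at these corners. Hence the box lies in $P$.
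\end{proof}

\subsection{Unit triangles}
In this subsection $v$ lies on no facet as in Lemma~\ref{lem:frustum}, and edges $1$ and $2$ span a unit triangle $T$. They end on
\[
a=1-x_1-x_2+c_3x_3+c_4x_4 .
\]
We have $c_3,c_4\geq0$ as there is no unit tetrahedron at $v$, and $(c_3,c_4)\neq(0,0)$ as $P$ is not thin. Say $c_4\geq1$. If edge $4$ is a unit edge, it ends on
\[
b=1-x_4+m_1x_1+m_2x_2+m_3x_3 .
\]
Here $m_3\geq-1$, and $m_1,m_2\geq0$ since $b\neq a$. Moreover $(m_1,m_2)\neq(0,0)$, since $F_3$ is not a frustum. Up to exchanging $x_1$ and $x_2$, there are thus two possibilities:
\begin{enumerate}
\item[(I)] edge $4$ is not a unit edge, or it is a unit edge with $m_1,m_2\geq1$;
\item[(II)] edge $4$ is a unit edge with $m_1\geq1$ and $m_2=0$.
\end{enumerate}

\begin{lemma}\label{lem:flip}
If $c_3,c_4\geq1$, then $v$ is good.
\end{lemma}

\begin{proof}
By (H2) and symmetry we may assume $z_4\geq2$.

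In case (I) we may also assume $z_2\geq2$. Let $\Pi$ be the parallelogram with corners $(1,0),(0,1),(1,1),(0,2)$. The box $\Pi\times\Pi$ has $\delta=(1,2,1,2)$. Use Lemma~\ref{lem:member} with $Y=T$. At each corner $a\geq x_3+x_4-1\geq0$. A corner with $x_3+x_4=2$ has $x_4>0$, and its carrier contains $v$. If edge $4$ is a unit edge, then $b\geq x_1+x_2-1\geq0$ at such a corner. So the box lies in $P$.

In case (II), the face $F_1\cap F_3$ is the trapezoid cut out by $x_2,x_4,a,b$. In particular the edges leaving $F_4$ at $0$ and at $e_2$ both end on $b$. If $z_1\geq2$, take
\[
[e_4;\,e_1,e_2,e_3-e_4,e_1+e_4],\qquad\delta=(2,1,1,2),
\]
and again $Y=T$. All corners have $a\geq0$. Those with $x_3+x_4=2$ have $x_1,x_4>0$ and $b\geq0$, and $x_2$ and $a$ do not both vanish there. So their carriers contain $0$ or $e_2$, and they lie in $P$.

If $z_1=1$, then $F_1$ is not thin, so $m_3\geq1$. Take the box \eqref{eq:tilted} and $Y=F_1\cap F_3$. Its corners satisfy $x_1\leq x_4\leq x_1+1$, hence $a\geq x_3$ and $b\geq x_3$. So the carrier of a corner with $x_1=x_3=1$ contains $v$. Edge $1$ at $v$ ends on $a$, which is nonnegative on the box. Thus the box lies in $P$.
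\end{proof}

From now on $c_3=0$. We write $c=c_4$ and $t=x_4$. Then $F_4$ is a prism, so $z_4\geq3$. The facets that meet it are $F_1,\dots,F_4$ and
\[
a=1-x_1-x_2+ct,\qquad f=\lambda-x_3,\quad\text{where }\lambda=h+p_1x_1+p_2x_2+qt .
\]
Suppose edges $3$ and $4$ span a second unit triangle. Then $\lambda=1-t+p_1x_1+p_2x_2$, with $p_1,p_2\geq0$ not both zero. If both are positive, then Lemma~\ref{lem:flip} applies to the second triangle. Otherwise we use the following lemma, which holds at any vertex of $P$.

\begin{lemma}\label{lem:two}
Suppose that at some vertex, edges $1$ and $2$ end on $a=1-x_1-x_2+ct$, and edges $3$ and $4$ end on $f=1-x_3-t+px_1$, where $c,p\geq1$. Then $(c,p)\neq(1,1)$, and the vertex is good. If $p\geq2$, then $P$ contains
\[
[0;\,e_2,e_3,e_1+e_4,e_1+2e_4],\qquad\delta=(2,1,1,3).
\]
\end{lemma}

\begin{proof}
If $c=p=1$, then $x_2+x_3+a+f=2$, against (H4). By symmetry let $p\geq2$. Both $F_1$ and $F_4$ are prisms, so $z_1,z_4\geq3$. Use Lemma~\ref{lem:member} with $Y=F_1$, which meets only $F_1,\dots,F_4,a,f$. On the box we have $a\geq t-x_1\geq0$ and $f\geq2x_1-t\geq0$. Both are positive at the corners with $x_1=2$, so their carriers contain the vertex. As edge $1$ ends on $a$, the box lies in $P$.
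\end{proof}

\begin{lemma}\label{lem:prism}
If $c_3=0$ and edges $3$ and $4$ do not span a unit triangle, then $v$ is good.
\end{lemma}

\begin{proof}
Write points of the hyperplane $x_3=0$ as $(x_1,x_2,t)$. Call a lattice point $y\in F_3$ {\em open} if $y+e_3\in P$. We have $\lambda\geq0$ on $P$ and $\lambda\geq1$ on $T$. Also $\lambda(0,0,1)\geq1$ by Lemma~\ref{lem:cube}(i). If edge $4$ is a unit edge, then $b\neq f$ and $m_3\geq0$.

\smallskip
{\em Step 1: height at most one.} By Lemma~\ref{lem:member}, the triangle $t=1$, $x_1,x_2,a\geq0$ lies in $F_3$, and a lattice point of $F_3$ with $t\leq1$ is open if $\lambda\geq1$ there. On this triangle $\lambda$ is positive wherever $a$ is. So the points of $\{0,1\}^2\times\{1\}$ are open, unless $c=1$ and $\lambda$ vanishes on the side $a=0$.

In the latter case $\lambda=\mu(1-t)+\kappa a$ with $\mu,\kappa\geq1$. At the vertex $e_1$, whose coordinates are $a,x_2,x_3,t$, the edge leaving $F_4$ then ends on $f$, so $\mu=1$ by \eqref{eq:end}. Also $x_1=1-a-x_2+t$. Lemma~\ref{lem:two} gives $\kappa\geq2$ and a box with $\delta=(2,1,1,3)$ in these coordinates. In the coordinates at $v$ this is again $(2,1,1,3)$. By symmetry we may assume $z_1\geq2$, so $v$ is good. We exclude this case from now on.

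Put $y_0=(1,1,2)$, $y_1=(1,0,2)$ and $y_2=(0,1,2)$. If $y_0$ and $y_1$ are open, then $P$ contains the box \eqref{eq:tilted}, and symmetrically for $y_0$ and $y_2$. So we may assume that
\begin{equation}\label{eq:assume}
\text{if $y_0$ is open, then neither $y_1$ nor $y_2$ is open.}
\end{equation}

\smallskip
{\em Step 2: if $y\in\{y_0,y_1,y_2\}$ lies in $F_3$ and $\lambda(y)\geq1$, then $y$ is open.} Suppose not, and let $G$ be given by Lemma~\ref{lem:member} for $y+e_3$ and $Y=F_4$. Note that $a(y)>0$. If $\lambda(y)\geq2$, then the carrier contains $v$ and $s_G=b$. This is impossible, as $b(y+e_3)\geq b(y)\geq0$.

So $\lambda(y)=1$, and by symmetry $y\in\{y_0,y_1\}$. The carrier $S$ is the triangle of $F_4$ with $f=0$ if $y=y_0$, and its side $x_2=0$ if $y=y_1$. As $s_G=1$ on $S$, we have $s_G=1-t+mf+m'x_2$, with $m'=0$ if $y=y_0$. Since $s_G(y)\geq0$, we get $m\geq1$.

Let $w$ be a vertex of $S$. It lies on two of the facets $x_1,x_2,a$, which cut out a line in $(x_1,x_2,t)$-space. From $w$, follow the unit edge to $G$, and then take one lattice step along the edge that leaves $f$. We reach a point of $P$ over this line with $f=1$ and $t=1+m$. So $\lambda\geq1$ on the line at $t=0$ and at $t=1+m$, and hence at $t=2$. The point $y$ is in the relative interior of the convex hull of these two or three points with $t=2$. Therefore $\lambda=1$ at each of them. This means that $h+2q=1$ and $p_1=0$, and that $p_2=0$ if $y=y_0$.

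We claim that $q=0$. We know that $q\leq0$ and $\lambda(0,0,1+m)=1+(m-1)q\geq1$, so the claim holds if $m\geq2$. If $m=1$, then the point we reached over the line $x_1=x_2=0$ is $2e_4$, so edge $4$ ends on $G$. In the coordinates at $v$, the coefficient of $t$ in $s_G$ is $q-1$, and \eqref{eq:end} gives $q=0$.

Thus $\lambda=1+p_2x_2$. Here $p_2\geq1$, since $\lambda\geq1$ on $T$ and $P$ is not thin. Moreover $(1+m)e_4\in P$, so edge $4$ is not a unit edge. By Lemma~\ref{lem:member} with $Y=T$, the points $y_0$ and $y_2$ lie in $F_3$. They have $\lambda\geq2$, so they are open by the first paragraph of this step. This contradicts \eqref{eq:assume}.

\smallskip
{\em Step 3: a computation.} Suppose edge $4$ is a unit edge ending on $b\neq f$, with $m_1\geq1$, and $\lambda(y_1)=0$. We claim that
\begin{equation}\label{eq:top}
b=1-t+x_1+m_2x_2,\qquad f=1-x_1-x_3+\kappa b+px_2,\qquad\kappa\geq1 .
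\end{equation}
Indeed, $\kappa:=-q$ is positive since $\lambda(1,0,0)\geq1$. The point $(1,0,1+m_1)$ lies in $F_3$, so $m_1=1$. Thus at the vertex $e_4$, the edge with direction $e_1+e_4$ is a unit edge ending on $f$. By \eqref{eq:end}, $f=1-x_1+px_2+p'x_3+\kappa b$ with $p'\geq-1$. Comparing the coefficients of $x_3$ gives $p'+\kappa m_3=-1$. As $m_3\geq0$, we get $m_3=0$ and $p'=-1$. This computation is valid in the coordinates at any vertex of $T$.

\smallskip
{\em Step 4: case} (I). By Lemma~\ref{lem:member} with $Y=T$, the points $y_0,y_1,y_2$, $(2,0,2)$ and $(0,2,2)$ lie in $F_3$. We first show that $\lambda(y_0)\geq1$. Suppose $\lambda(y_0)=0$. Then $p_1,p_2\leq0$, and $\lambda(2,0,2)=0$ because $y_0$ is the midpoint of the last two points. If $p_1=p_2=0$, then $\lambda$ is a multiple of $2-t$. Being a slack of $F_3$, it equals $2-t$. So $x_3+t+f=2$, against (H4).

Say $p_1<0$. Then $(2,1,2)\notin F_3$. By Lemma~\ref{lem:member} with $Y=T$, its carrier does not contain $v$. Hence $c=1$, and the edges leaving $F_4$ at $e_1$ and $e_2$ are unit edges that end on one facet $G$. This facet is not $f$, by the exclusion in Step 1. Write $s_G$ in the coordinates $a,x_2,x_3,t$ at $e_1$. The coefficient of $x_2$ is zero, since $s_G(e_2)=1$. The coefficient of $a$ is nonnegative since $G$ does not contain $v$, and it is nonzero since $F_3$ is not a frustum. The point $(2,0,2)$ has $(a,x_2,t)=(1,0,2)$. So Step 3 at $e_1$ gives
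\[
s_G=1-t+a=2-x_1-x_2,\qquad f=1-a-x_3+\kappa s_G+px_2 ,
\]
and $p=\lambda(y_0)=0$. Thus $G$ is a prism and $x_1+x_2+s_G=2$, again contradicting (H4).

So $y_0$ is open. By \eqref{eq:assume} and Step 2, $\lambda(y_1)=\lambda(y_2)=0$. Then $\lambda(0,0,2)=-\lambda(y_0)<0$, so edge $4$ is a unit edge. Applying Step 3 with both orders of $x_1,x_2$ gives
\[
b=1-t+x_1+x_2,\qquad f=1-x_1-x_2-x_3+\kappa b .
\]
The facet $b$ is a unit tetrahedron, so $\kappa\geq2$ by (H1). We may assume $z_1\geq2$. Consider
\begin{equation}\label{eq:last}
[0;\,e_1,e_3,e_1+e_4,e_2+e_4],\qquad\delta=(2,1,1,2).
\end{equation}
In the coordinates $x_1,x_2,x_3,b$ at the vertex $e_4$, its corners form the sets $C\times\{1\}$ and $(C+e_1)\times\{2\}$. We have $f\geq0$ on the first set and $f>0$ on the second. The edge that leaves $b$ at $e_4$ ends on $t$, which is nonnegative on the box. By Lemma~\ref{lem:member} applied to the facet $b$, the box lies in $P$.

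\smallskip
{\em Step 5: case} (II). The edges leaving $F_4$ at $0$ and at $e_2$ end on $b$. By Lemma~\ref{lem:member} with $Y=T$, the points $y_1$ and $(1,2,2)$ lie in $F_3$, and so does their midpoint $y_0$. If $\lambda(y_1)>0$, then $\lambda(y_0)>0$, against \eqref{eq:assume} and Step 2. So $\lambda(y_1)=0$, and \eqref{eq:top} holds with $m_2=0$ and $p=\lambda(y_0)\geq0$.

Now $t+b=1$ on $F_1$. Hence $z_1\geq2$, and at every vertex of $F_1\cap F_4$ the edge leaving $F_4$ ends on $b$. Lemma~\ref{lem:member} with $Y=F_4$ gives the following test. A lattice point with $t\leq2$ lies in $P$ if $x_1,x_2,x_3,t,a,b,f$ are nonnegative there and, in case $t=2$, both $x_2+a$ and $x_3+f$ are positive.

Suppose $p\geq1$. On the box \eqref{eq:last} we have $a,b\geq0$ and $x_3+f\geq2-t+x_2\geq1$, and its corners with $t=2$ have $x_2=1$. So it lies in $P$.

Suppose $p=0$. Then the facet $b$ is a prism. If $\kappa=1$ then $x_3+t+f=2$, and if $c=1$ then $x_2+a+b=2$. So $\kappa,c\geq2$ by (H4). Take $[0;\,e_2,e_3,e_4,2e_1+e_4]$, with $\delta=(2,1,1,2)$. At its corners $(x_1,t,b)$ is $(0,0,1)$, $(0,1,0)$, $(2,1,2)$ or $(2,2,1)$. So $x_3+f\geq1-x_1+2b\geq1$ and $a\geq2t-x_1\geq0$, with $a>0$ when $t=2$. Thus this box lies in $P$.
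\end{proof}

\subsection{The remaining vertices}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemmas~\ref{lem:frustum}--\ref{lem:prism}, a vertex is good if it lies on a unit triangle or on an exceptional facet. Let $v$ be any other vertex. By Proposition~\ref{prop:nobox} and Lemma~\ref{lem:cube}, each facet at $v$ contains its unit cube. So all corners of $[0,1]^4$ lie in $P$, except possibly $\one$. If $\one\notin P$, then by Lemma~\ref{lem:cube}, $P$ contains no box and has a face $\ell\Delta_r$ with $\ell<r$. By (H1) we have $r\leq3$, so $P$ has a unit triangle or a facet $2\Delta_3$. The vertices of that face are good, so $P$ does contain a box. Hence $[0,1]^4\subset P$, and $v$ is good.

Finally, consider the tips. A tip that lies in a box is one of its corners. A vertex at which some slack equals $1$ has a unit edge, so no coordinate of a tip equals $1$. Look at each box above in the coordinates in which it was defined. It has at most one corner with no coordinate equal to $1$, with two exceptions: the box of Lemma~\ref{lem:two} and the last box of Lemma~\ref{lem:prism}. These have two such corners, but one is the origin, which has a unit edge. So every box contains at most one tip. If $v$ itself is a tip, then it has no unit edge. Its box is then the unit cube, or the box $[0,1]^3\times[1,2]$ of Lemma~\ref{lem:raise} for a facet $2\Delta_3$.
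\end{proof}

\section{Higher dimensions and stable auctions.}
\label{sec:higher}

We have not settled the Smooth Polytope Conjecture for $n\geq5$. The tools of \S\ref{sec:smooth} and \S\ref{sec:boxes} work in every dimension, apart from the planar Theorem~\ref{thm:plane}. The obstacles lie elsewhere. Lemma~\ref{lem:boundary} would need Proposition~\ref{prop:three} in dimension $n-1$, and its part (e) relies on faces of codimension two being polygons. The number of ways in which small simplices can meet also grows with $n$.

Nor do we prove the stronger Oda Conjecture, in which one summand is smooth and the other is any lattice polytope with a coarser normal fan. Tran and Yu \cite{TY} showed that it is equivalent to the existence of competitive equilibrium in stable auctions with smooth aggregate demand, and to our knowledge it is open for $n\geq3$. Corollary~\ref{cor:round} asks for the same box in both summands, and a singular summand may contain no box at all.

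\end{document}
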